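\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\Haus}{\dim_{\mathrm{H}}}
\newcommand{\Pack}{\dim_{\mathrm{P}}}
\newcommand{\uBoxd}{\overline{\dim}_{\mathrm{B}}\,}
\newcommand{\lBoxd}{\underline{\dim}_{\mathrm{B}}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Distance sets below the Falconer threshold]{Dimension growth for distance sets\\ below the Falconer threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 28A80, secondary: 11B13, 52C10.}
\keywords{distance set, box dimension, Hausdorff dimension, sumset, entropy.}

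\begin{abstract}
We prove that if a Borel set $F\subseteq\R^d$ has Hausdorff dimension $s$, then its distance set has lower box dimension at least $\min\{1,(2/d-1/d^2)s\}$. The classical coefficient is $1/d$, and lattice examples show that no coefficient larger than $2/d$ is possible. We obtain the same bound for the packing dimensions of pinned distance sets. For iterated sumsets of the set of squared distances we reach the optimal coefficient $2/d$ in the limit. The proof uses Hochman's inverse theorem to turn the problem into an additive question about sets of scales, which is then answered by an inequality of Besicovitch and Mann.
\end{abstract}

\maketitle

\section{Introduction}

It is an old problem to decide how few distances a large set can determine. The \emph{distance set} of $F\subseteq\R^d$, and the \emph{pinned distance set} at a point $y$, are
\[
D(F)=\{|x-y| : x,y\in F\}\qquad\text{and}\qquad D_y(F)=\{|x-y| : x\in F\}.
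\]
A cubic grid of $n$ points determines $O(n^{2/d})$ distances, and Erd\H{o}s conjectured that for $d\geq2$ the exponent $2/d$ cannot be lowered. This was proved in the plane by Guth and Katz \cite{GK}, and for $d\geq3$ in a recent preprint \cite{O2}.

Falconer \cite{Fa1} posed the corresponding problem for dimension. For $0<s\leq d/2$ he used grids to build compact sets of Hausdorff dimension $s$ whose distance sets have lower box dimension at most $2s/d$. The conjecture that $D(F)$ has positive length when $\Haus F>d/2$ has also been settled recently, see \cite{O1,ILLLR}. That theorem does not cover smaller sets. Nor does the discrete theorem, since it does not say that the distances it finds are well separated. For smaller sets the examples suggest the bound
\begin{equation}\label{expected}
\lBoxd D(F)\geq \frac{2}{d}\Haus F\qquad(\Haus F\leq d/2,\ d\geq2).
\end{equation}

Fraser, Howroyd and Yu \cite{FHY} considered distance sets of small sets as an application of their work on iterated sumsets. They showed that $\uBoxd D(F)\geq \uBoxd F/d$. Using Hochman's inverse theorem for entropy \cite{Ho}, they also showed that the analogous inequality for Assouad dimension is strict when that dimension lies in $(0,d)$. The coefficient $1/d$ is a natural barrier, because it is what the $d$th power of a subring of $\R$ of intermediate dimension would give. Shmerkin \cite{Sh} passed it by a small unspecified amount under further hypotheses.

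Explicit improvements have been confined to the plane and to dimensions near $d/2$. Write $s=\Haus F$. For planar sets with $s\leq1$, work of Shmerkin and Wang \cite{SW}, Fiedler and Stull \cite{FS} and Cholak et al.\ \cite{CCLLMS} led to the lower bound $3s/4$ for $\sup_{y\in F}\Haus D_y(F)$. See \cite{IY} for further planar estimates. In higher dimensions Shmerkin and Wang obtained bounds slightly above $1/2$ at $s=d/2$. Du, Ou, Ren and Zhang \cite{DORZ} proved the bound $\min\{1,\frac{2d+1}{d+1}s-(d-1)\}$ for $s\leq d-1$, which equals $\frac{d+2}{2(d+1)}$ at $s=d/2$. Cs\"ornyei and Stull \cite{CS} obtained $2/3$ for pinned distances when $d\in\{3,4\}$ and $s>d/2$. For $d\geq3$ and small $s$ we know of no general bound which improves on $s/d$ by an explicit amount. The purpose of this paper is to prove \eqref{expected}, up to the factor $1-\frac1{2d}$, for every $d$ and every $s$.

All logarithms are to base 2. We write $[x]_m$ for the half-open dyadic cube of side $2^{-m}$ which contains $x$, and we call $m$ its \emph{level}. If a bounded set $E$ meets $N(E,2^{-m})$ cubes of level $m$, then its \emph{lower box dimension} is
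\[
\lBoxd E=\liminf_{m\to\infty}\frac{\log N(E,2^{-m})}{m}.
\]
The limsup gives $\uBoxd E$. As in \cite{FHY}, for an unbounded set we take the supremum over bounded subsets. The \emph{packing dimension} $\Pack E$ is the infimum of $\sup_i\uBoxd E_i$ over countable covers of $E$ by bounded sets $E_i$. Background on these notions is in \cite{Fa2}. Implicit constants depend only on $d$ unless a subscript says otherwise.

\section{Results}

\subsection{Dimension estimates for distance sets of small sets}

Put
\[
c_d=\frac2d-\frac1{d^2}=1-\Big(1-\frac1d\Big)^2 .
\]
Our main result needs no regularity or non-concentration assumption.

\begin{thm}\label{main}
If $F\subseteq\R^d$ is a non-empty Borel set, then
\[
\lBoxd D(F)\geq\min\{1,\ c_d\Haus F\}.
\]
\end{thm}

Together with Falconer's examples, which we recall in Section \ref{examples}, this locates the extremal value. For $d\geq2$ and $0<s\leq d/2$,
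\[
\Big(1-\frac1{2d}\Big)\frac{2s}{d}\ \leq\ \inf\{\lBoxd D(F) : F\subseteq\R^d\text{ Borel},\ \Haus F=s\}\ \leq\ \frac{2s}{d}.
\]
In $\R^3$ the coefficient rises from $1/3$ to $5/9$, against an expected $2/3$. Note that the hypothesis concerns the Hausdorff dimension of $F$, whereas the bound in \cite{FHY} only uses its upper box dimension.

The number $c_d$ has appeared before. It is the exponent found by Solymosi and Vu \cite{SV} for distinct distances in finite sets which are evenly spread in a cube. Its reciprocal is the threshold found by Du and Zhang \cite{DZ} for $D(F)$ to have positive length. Our argument uses neither result.

There is also a pinned version.

\begin{thm}\label{pinned}
If $F\subseteq\R^d$ is a non-empty Borel set, then
\[
\sup_{y\in F}\Pack D_y(F)\geq\min\{1,\ c_d\Haus F\}.
\]
\end{thm}

At $\Haus F=d/2$ both theorems give $1-\frac1{2d}$. This tends to 1 as $d$ grows, while the bounds of \cite{SW,DORZ} tend to $1/2$. On the other hand, the bounds of \cite{DORZ,CS} hold for Hausdorff dimension, about which we make no claim. In the plane stronger results are known, so the new cases are those with $d\geq3$.

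\subsection{A sharp bound for iterated sumsets of squared distances}

Let $Q(F)=\{|x-y|^2:x,y\in F\}$, and let $kQ(F)$ be the sum of $k$ copies of this set. Under repeated addition the loss in Theorem \ref{main} disappears.

\begin{cor}\label{sums}
If $F\subseteq\R^d$ is a non-empty Borel set and $k\geq1$, then
\[
\lBoxd kQ(F)\geq\min\Big\{1,\ \Big(\frac2d-\frac1{kd^2}\Big)\Haus F\Big\}.
\]
In particular, $\lim_{k\to\infty}\lBoxd kQ(F)\geq\min\{1,2\Haus F/d\}$.
\end{cor}

The last inequality is sharp for every $d$ and every value of $\Haus F$, see Proposition \ref{lattice}.

\subsection{A statement for measures}

In Section \ref{deductions} we deduce all of these results from one theorem about thin annuli. For $s>0$, call a Borel probability measure $\mu$ on $\R^d$ \emph{$s$-admissible} if
\begin{enumerate}[(i)]
\item its support lies in $[0,1)^d$ and has diameter less than 1,
\item there is a constant $C_0$ with $\mu(B(x,r))\leq C_0r^s$ for all $x$ and $r$,
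\item every affine hyperplane has measure zero.
\end{enumerate}
Write $Z(x,y)=|x-y|^2$ and, for integers $m\geq0$,
\[
I_m(x,y)=-\log\mu\{x' : [Z(x',y)]_m=[Z(x,y)]_m\}.
\]
For $x,y\in\supp\mu$ this is non-decreasing in $m$, and $I_0=0$.

\begin{thm}\label{measures}
If $\mu$ is $s$-admissible and $0<\gamma_0<\min\{1,c_ds\}$, then
\[
\liminf_{K\to\infty}\ (\mu\times\mu)\{(x,y): I_K(x,y)>\gamma_0K\}>0.
\]
\end{thm}

The idea of the proof is as follows. Let $X$ and $Y$ be independent with law $\mu$. Call a scale $a$ a \emph{gap} if the binary digits of $Z(X,Y)$ just after place $a$ carry less than full information. At each scale $b$, the law of $X$ conditioned on $Y$ and on the distance lies near a plane of some dimension $p_b$. Likewise, at scale $l$ the law of $Y$ lies near a plane of dimension $q_l$. The term $-2X\cdot Y$ in $Z(X,Y)$ couples these two planes at scale $b+l$. The inverse theorem shows that they are usually orthogonal when $b+l$ is a gap. Hence, for $1\leq k\leq d-1$, the sumset
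\[
\{b:p_b\geq k\}+\{l:q_l\geq d-k\}
\]
almost avoids the gaps. If there are few distances, then there are many gaps, so these sets of scales are small. This in turn bounds $s$ from above.

Several earlier ideas are related to this one. Orponen \cite{Or} and Wu \cite{Wu} applied inverse theorems to pairs of projections of regular planar sets and measures. Orponen and Shmerkin \cite{OS} treat families of directions which are far from flat at most scales, and they announce applications to pinned distances in a companion paper by Cohen, Shmerkin, Wang and Zakharov. Our measures may be flat, or fail to branch, at most scales. Choosing scales to suit the branching of a measure was introduced to the distance problem by Keleti and Shmerkin \cite{KS}. The way in which two non-orthogonal directions force uniformity in a third resembles the high entropy method of Einsiedler and Katok \cite{EK}.

\section{Hochman's inverse theorem and the Besicovitch--Mann inequality}

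\subsection{Entropy}

For a compactly supported probability measure $\alpha$ on $\R$, let $H(\alpha,T)$ be its Shannon entropy with respect to the dyadic intervals of level $T$. We also write $H(\cdot\mid\cdot)$ for the conditional entropy of a discrete random variable. The following standard facts are used freely.
\begin{itemize}
\item Translating a random variable, or perturbing it by $O(2^{-T})$, changes its entropy at level $T$ by $O(1)$. Also $H(\alpha*\beta,T)\geq H(\alpha,T)-O(1)$.
\item If two distributions on $m$ points are at total variation distance $\theta$, then their entropies differ by at most $\theta\log m+1$.
\item Total variation distance is at most the square root of relative entropy (Pinsker's inequality).
\end{itemize}

We write $\alpha_J$ for the normalised restriction of a measure $\alpha$ to a set $J$. A dyadic interval $J$ of level $k$ is \emph{$(\eps,m)$-uniform} for $\alpha$ if $H(\alpha_J,k+m)\geq(1-\eps)m$. It is \emph{$(\eps,m)$-atomic} if $H(\alpha_J,k+m)\leq\eps m$.

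\begin{thm}[{\cite[Theorem 2.7]{Ho}}]\label{hochman}
For every $\eps>0$ and $m\in\mathbb N$ there is $\delta>0$ such that the following holds for all large $T$. Let $\alpha,\beta$ be probability measures on $[0,1]$ with $H(\alpha*\beta,T)<H(\alpha,T)+\delta T$. Then for at least $(1-\eps)T$ of the levels $k\in\{0,\dots,T\}$, either the level $k$ intervals which are $(\eps,m)$-uniform for $\alpha$ have total $\alpha$-mass greater than $1-\eps$, or those which are $(\eps,m)$-atomic for $\beta$ have total $\beta$-mass greater than $1-\eps$.
\end{thm}

\begin{cor}\label{inverse}
Given $R,\sigma>0$ and $m\in\mathbb N$, the following holds for all large $T$. If $\alpha,\beta$ are probability measures on $[-R,R]$ and $H(\alpha*\beta,T)\leq H(\alpha,T)+\sqrt T$, then all but at most $\sigma T$ of the integers $0\leq k<T$ satisfy
\[
H(\alpha,k+m)-H(\alpha,k)\geq m-\sigma\qquad\text{or}\qquad H(\beta,k+m)-H(\beta,k)\leq\sigma .
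\]
\end{cor}

\begin{proof}
Choose an integer $h\geq1$ with $2^{h-1}>R$. The map $z\mapsto2^{-h}z+1/2$ moves both measures into $[0,1]$ and raises dyadic levels by $h$. Apply Theorem \ref{hochman} to the images, at level $T+h$ and with $\eps=\sigma/(4m)$. The difference $H(\alpha,k+m)-H(\alpha,k)$ is the $\alpha$-average of $H(\alpha_J,k+m)$ over the intervals $J$ of level $k$. In the first alternative it is therefore at least $m-2\eps m$. In the second alternative the corresponding difference for $\beta$ is at most $2\eps m$.
\end{proof}

\subsection{Sumsets which avoid a dense set}

The next lemma is a form of an inequality of Besicovitch \cite{Be} and Mann \cite{Ma}. We include its short proof.

\begin{lma}\label{mann}
Let $J$ be a finite interval of integers, and let $B,C\subseteq J$ satisfy $\min J\in B$ and $\max J\in C$. Let $\delta>0$, and let $S$ be a set of non-negative integers with $\#(S\cap[0,t))\geq\delta t$ for $1\leq t\leq\#J$. If $C$ is disjoint from $B+S+\{0,1\}$, then
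\[
\#B+\#C\leq(1-\delta)\#J.
\]
\end{lma}

\begin{proof}
Since $0\in S$, the sets $B$ and $C$ are disjoint. Read from left to right, $B\cup C$ splits into blocks, each made of a maximal run of elements of $B$ followed by a maximal run of elements of $C$. Consider one block. Let $b$ be its first element, $c$ its first element in $C$, and $c'$ its last element. It is enough to find $\delta(c'-b+1)$ integers in $[b,c']$ which lie outside $B\cup C$.

Let $t\in S\cap[0,c'-b]$. The disjointness assumption rules out $t=c-b-1$ and $t=c'-b$. If $t<c-b-1$, assign to $t$ the integer $c-t-1$. It is not in $B$, and it lies in $(b,c)$, so it is not in $C$. If $t>c-b-1$, assign to $t$ the integer $b+t+1$. It is not in $C$, and it lies in $(c,c']$, so it is not in $B$. The assignment is injective, and there are at least $\delta(c'-b+1)$ values of $t$.
\end{proof}

Our sumsets will only avoid a given set approximately. To deal with this we use the arithmetic removal lemma, applied in a cyclic group of order comparable to $M$.

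\begin{thm}[{Green \cite{Gr}}]\label{removal}
For every $\eps>0$ there is $\kappa>0$ such that the following holds for all large $M$. If $A,B,C\subseteq\{-1,\dots,M\}$ and the equation $a+b=c$ has at most $\kappa M^2$ solutions in $A\times B\times C$, then all solutions can be destroyed by deleting at most $\eps M$ elements from each set.
\end{thm}

Call a function $f:\{0,\dots,M\}\to[0,1]$ \emph{$(\gamma,\eps)$-light} if
\[
\sum_{a=m}^Mf(a)\leq\gamma(M+1-m)+\eps M\qquad(0\leq m\leq M).
\]

\begin{lma}\label{weighted}
Let $0<\gamma<1$ and $0<\eps<(1-\gamma)^2$. There is $\kappa>0$ such that the following holds for all large $M$. Let $A,B,\Gamma\subseteq\{0,\dots,M\}$, and suppose that $f$, $g$ and $1-\mathbf 1_\Gamma$ are $(\gamma,\eps)$-light. If at most $\kappa M^2$ triples $(a,b,j)\in A\times B\times\{0,1\}$ satisfy $a+b+j\in\Gamma$, then
\[
\sum_{a\in A}f(a)+\sum_{b\in B}g(b)\leq(\gamma+11\sqrt\eps)M.
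\]
\end{lma}

\begin{proof}
Apply Theorem \ref{removal} with $C=\Gamma$ and with $C=\Gamma-1$, and delete the elements it provides. Now no triple satisfies $a+b+j\in\Gamma$. The sum to be estimated has dropped by at most $4\eps M$, and $1-\mathbf 1_\Gamma$ is $(\gamma,3\eps)$-light. If $A$ or $B$ is empty, the result follows from lightness. Otherwise let $a_0=\min A$ and $b_0=\min B$.

Choose $M'\in\{-1,\dots,M\}$ to minimise $\#(\{0,\dots,M'\}\setminus\Gamma)-(\gamma+\sqrt\eps)M'$. Comparison with $M$ gives
\[
(\gamma+\sqrt\eps)(M-M')\leq\gamma(M-M')+3\eps M,
\]
so $M-M'\leq3\sqrt\eps M$. Comparison with $M'-t$ shows that $S=\{t\geq0:M'-t\in\Gamma\}$ satisfies
\[
\#(S\cap[0,t))\geq(1-\gamma-\sqrt\eps)t\qquad(1\leq t\leq M'+1).
\]

If $a_0+b_0>M'$, then lightness bounds the two sums together by
\[
\gamma(2M+2-a_0-b_0)+2\eps M\leq\gamma(2M-M'+1)+2\eps M.
\]
If $a_0+b_0\leq M'$, let $J=\{b_0,\dots,M'-a_0\}$ and apply Lemma \ref{mann} to $B\cap J$ and $(M'-A)\cap J$. This gives
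\[
\#(A\cap[0,M'-b_0])+\#(B\cap[0,M'-a_0])\leq(\gamma+\sqrt\eps)(M'-a_0-b_0+1).
\]
By lightness, the other elements of $A$ and $B$ contribute at most
\[
\gamma(M-M'+b_0)+\gamma(M-M'+a_0)+2\eps M.
\]
In both cases the original sum is at most $\gamma(2M-M'+1)+\sqrt\eps(M+1)+6\eps M$. For large $M$ this is at most $(\gamma+11\sqrt\eps)M$.
\end{proof}

\section{Proofs}

Section \ref{slow} reduces Theorem \ref{measures} to Proposition \ref{key}. Sections \ref{rank} and \ref{gaps} contain the geometric lemmas, and the proposition is proved in Section \ref{keyproof}. The results for sets follow in Section \ref{deductions}.

\subsection{Proof of Theorem \ref{measures}: choosing the final scale}\label{slow}

Fix $\mu$ and $\gamma_0$ as in the theorem. Then fix $\gamma$ and $\eps>0$ with
\begin{equation}\label{parameters}
\gamma_0<\gamma<\gamma+22\sqrt\eps<\min\{1,c_ds\}.
\end{equation}
Call an ordered pair $(x,y)$ \emph{$n$-slow} if
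\[
I_n(x,y)-I_m(x,y)\leq\gamma(n-m)+\eps n\qquad(0\leq m\leq n).
\]
From now on $X,Y,P_1,\dots,P_d$ are independent points with law $\mu$. Let $\mathcal S_n$ be the event that $(X,Y)$ and all the pairs $(X,P_i)$ and $(Y,P_i)$ are $n$-slow.

\begin{prop}\label{key}
$\PP(\mathcal S_n)\to0$ as $n\to\infty$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{measures}, assuming Proposition \ref{key}]
Suppose that $\PP(I_K(X,Y)\leq\gamma_0K)\to1$ along a sequence of values of $K$. Put $\theta=(1-\gamma_0/\gamma)/2$.

Consider a pair with $I_K\leq\gamma_0K$, and let $n^*\in\{0,\dots,K\}$ minimise $I_m-\gamma m$. Then $-\gamma n^*\leq(\gamma_0-\gamma)K$, so $n^*\geq2\theta K$. Moreover $I_{n^*}-I_m\leq\gamma(n^*-m)$ for $m\leq n^*$. Round $n^*$ down to a multiple $n$ of $\lfloor\eps\theta K\rfloor$. Then $n\geq\theta K$ and the pair is $n$-slow. Regard $n$ as the colour of the pair. For large $K$ there are at most $2/(\eps\theta)$ colours.

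By Ramsey's theorem there is $R$, independent of $K$, such that every edge colouring of the complete graph on $R$ vertices with this many colours has a monochromatic clique of size $d+2$. Take independent points $X_1,\dots,X_R$ with law $\mu$. With probability tending to 1, all pairs $(X_i,X_j)$ with $i<j$ receive a colour. Hence there are a colour $n$ and $d+2$ indices which form a clique of colour $n$ with probability bounded below independently of $K$. Name the corresponding points $X,Y,P_1,\dots,P_d$, in increasing order of index. Then $\PP(\mathcal S_n)$ is bounded below for arbitrarily large $n$, contrary to Proposition \ref{key}.
\end{proof}

\subsection{Information and rank}\label{rank}

Let $\phi(t)$ be the supremum of the $\mu$-masses of the closed $t$-neighbourhoods of affine hyperplanes. Then $\phi(t)\to0$ as $t\to0$, since otherwise a limit of hyperplanes would have positive mass.

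Let $L$ be a large integer. It will tend to infinity only after $n$ does. For $a\geq0$ define
\[
u_a(x,y)=\min\Big\{1,\frac{I_{a+L}(x,y)-I_a(x,y)}{L}\Big\},\qquad \bar u_a(x)=\frac1d\sum_{i=1}^du_a(x,P_i),
\]
where $u_a=1$ if $I_a$ is infinite. A probability distribution has at most $2^t$ atoms of mass at least $2^{-t}$. This gives the following, for any fixed $y$ and $0\leq t\leq L$.
\begin{equation}\label{heavy}
\begin{minipage}{0.85\textwidth}
Within each interval of level $a$, the values $Z(x,y)$ for which $Lu_a(x,y)\leq t$ lie in at most $2^t$ intervals of level $a+L$.
\end{minipage}
\end{equation}

Let $G$ be a set of positive measure inside a cube of level $b$. Its \emph{covariance at level $b$} is the covariance matrix of $2^bx$ when $x$ has law $\mu_G$. Its \emph{rank at level $b$} is the number of eigenvalues of this matrix which exceed $4^{-L}$. The next lemma expresses the fact that a point in a set of rank $p$ is essentially determined by its distances to $p$ random pins.

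\begin{lma}\label{inforank}
There is a function $\omega$, depending only on $\mu$ and $\eps$, with $\omega(L)\to0$ as $L\to\infty$ and with the following property. Let $b\geq L$ and let $G$ have rank $p$ at level $b$. Let $x$ have law $\mu_G$, independently of the $P_i$, and put $v=-\frac1L\log\mu_G([x]_{b+L})$. Then
\[
\EE\,(v-p\,\bar u_b(x)-\eps)_+\leq\omega(L).
\]
\end{lma}

\begin{proof}
Let $x_0$ be the mean of $\mu_G$, and let $W$ be the span of the eigenvectors belonging to the $p$ large eigenvalues. By Chebyshev's inequality, the set
\[
E=\{z\in G:\dist(z,x_0+W)\leq L2^{-b-L}\}
\]
has $\mu_G(E)\geq1-d/L^2$.

Let $e_i$ be the orthogonal projection of $x_0-P_i$ onto $W$. For $i\leq p$, given $P_1,\dots,P_{i-1}$, choose a unit vector $w\in W$ orthogonal to $e_1,\dots,e_{i-1}$. The probability that $|w\cdot(x_0-P_i)|<1/L$ is at most $\phi(1/L)$. So, with probability at least $1-d\phi(1/L)$, the vectors $e_1,\dots,e_p$ span a parallelepiped of volume at least $L^{-p}$. Fix pins with this property. Since $|e_i|\leq1$, the map $w\mapsto(w\cdot e_i)_{i\leq p}$ on $W$ has an inverse of norm $O(L^d)$.

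For $z\in G$, since $b\geq L$,
\[
Z(z,P_i)=Z(x_0,P_i)+2(z-x_0)\cdot(x_0-P_i)+O(2^{-b-L}).
\]
It follows that two points of $E$ which share the intervals $[Z(\cdot,P_i)]_{b+L}$ for all $i\leq p$ are at distance $O(L^{d+1}2^{-b-L})$. This is also true when $p=0$. Each function $Z(\cdot,P_i)$ maps $G$ into $O(1)$ intervals of level $b$. By \eqref{heavy}, for integers $0\leq t_1,\dots,t_p\leq L$, the set
\[
\{z\in E: Lu_b(z,P_i)\leq t_i\text{ for all }i\leq p\}
\]
therefore meets at most $L^{O(1)}2^{t_1+\dots+t_p}$ cubes of level $b+L$.

Suppose that $x\in E$ and $v>\sum_{i\leq p}u_b(x,P_i)+\eps$, and put $t_i=\lceil Lu_b(x,P_i)\rceil$. Then $x$ lies in one of the cubes just counted, and this cube has $\mu_G$-mass at most $2^{d-\eps L-t_1-\dots-t_p}$. Summing over the $t_i$ gives
\[
\PP\Big(v>\sum_{i\leq p}u_b(x,P_i)+\eps\Big)\leq \frac d{L^2}+d\phi(1/L)+L^{O(1)}2^{-\eps L}.
\]
The same bound holds for each of the at most $2^d$ ways of choosing $p$ pins. For at least one choice the sum is at most $p\,\bar u_b(x)$. Hence $\PP(v>p\,\bar u_b(x)+\eps)\to0$ as $L\to\infty$, uniformly in $b$ and $G$. Finally, $\PP(v>d+t)\leq2^{-tL}$ for $t>0$, so $\EE(v-d)_+\leq2/L$. These two estimates prove the lemma.
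\end{proof}

\subsection{Gaps force orthogonality}\label{gaps}

For a given $n$ and for $b\geq0$, put
\[
G_b=\{x\in[X]_b : [Z(x,Y)]_n=[Z(X,Y)]_n\}.
\]
Given $Y$, $[X]_b$ and $[Z(X,Y)]_n$, the point $X$ has law $\mu_{G_b}$. Let $\Sigma_b$ and $p_b$ be the covariance and rank of $G_b$ at level $b$. Let $\Sigma'_l$ and $q_l$ be the covariance and rank of $[Y]_l$ at level $l$. The set of \emph{gaps} is
\[
\Gamma=\{a\geq0:u_a(X,Y)<1-\eps\}.
\]
All of these objects are functions of $(X,Y)$. Below, $b$ and $l$ range over non-negative integers.

\begin{lma}\label{orthogonal}
For fixed $L$, $\tau\in(0,1)$ and $j\in\{0,1\}$,
\[
\limsup_{n\to\infty}\frac1{n^2}\sum_{b+l\leq n}\PP\big(b+l+j\in\Gamma\text{ and }\tr(\Sigma_b\Sigma'_l)\geq\tau\big)\leq2^{-\eps L}.
\]
\end{lma}

\begin{proof}
Fix an integer $r>L$ and put $\sigma=2^{-r}$. Fix $T\geq4^r$ large enough for Corollary \ref{inverse} with this $\sigma$, with $m=2r$ and with $R=3d$. Write $Z=Z(X,Y)$.

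\emph{Step 1: most pairs of scales share little information.} Put
\[
h(a,b)=H([Z]_{a+T}\mid Y,[X]_b,[Z]_a).
\]
This lies in $[0,T]$ and is non-increasing in $b$. Hence $\sum_b(h(a,b)-h(a,b+T))\leq T^2$ for each $a$. So all but at most $(n+1)T^4$ of the pairs $(b,l)$ with $a:=b+l\leq n$ satisfy
\begin{equation}\label{mutual}
h(a,b)-h(a,b+T)\leq T^{-2}.
\end{equation}
Fix such a pair for Steps 2--4.

\emph{Step 2: moving the pin produces a convolution.} Given $(X,Y)$, sample $Y'$ from $\mu_{[Y]_l}$. Then $(X,Y')$ has the same law as $(X,Y)$. Let $t$ be uniform in $[0,1)$ and independent of everything else. Let $\mathcal F$ be the $\sigma$-algebra generated by $Y$, $Y'$, $t$, $[X]_b$ and $[Z]_a$. Since $X$ is independent of $(Y,Y',t)$, its law given $\mathcal F$ depends only on $Y$, $[X]_b$ and $[Z]_a$. Define
\[
\zeta=2^aZ\bmod1\in[0,1),\qquad\xi=2^bX\bmod\mathbb Z^d\in[0,1)^d,\qquad\eta=2^{l+1}(Y-Y').
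\]
The coordinates of $\eta$ lie in $[-2,2]$. Put $Z'=Z(X,Y')$. Since $Z'-Z=2X\cdot(Y-Y')+|Y'|^2-|Y|^2$, we have
\begin{equation}\label{identity}
2^aZ'=\zeta+(\xi\cdot\eta+t)+(\text{an $\mathcal F$-measurable quantity}).
\end{equation}
Let $\alpha$, $\beta$ and $\lambda$ be the laws, given $\mathcal F$, of $\zeta$, of $\xi\cdot\eta+t$ and of their sum. Then $\EE H(\alpha,T)=h(a,b)$. By \eqref{identity}, $H([Z']_a\mid\mathcal F)=O(1)$, and so
\begin{align*}
\EE H(\lambda,T)&\leq H([Z']_{a+T}\mid\mathcal F)+O(1)\\
&\leq H([Z']_{a+T}\mid Y',[X]_b,[Z']_a)+O(1)=\EE H(\alpha,T)+O(1).
\end{align*}

The left side of \eqref{mutual} is the mutual information of $[\zeta]_T$ and $[\xi]_T$ given $\mathcal F$. By Pinsker's inequality, their joint conditional law is on average within $1/T$, in total variation, of the product of its marginals. Rounding $\zeta$ and $\xi$ to level $T$ changes $\zeta+\xi\cdot\eta+t$ by $O(2^{-T})$, and this sum meets only $O(2^T)$ intervals of level $T$. Therefore $\EE|H(\lambda,T)-H(\alpha*\beta,T)|=O(1)$.

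We conclude that $H(\alpha*\beta,T)-H(\alpha,T)$ has expectation $O(1)$. It is also bounded below by $-O(1)$, so it exceeds $\sqrt T$ with probability $O(T^{-1/2})=O(\sigma)$. Define the $\mathcal F$-measurable events
\begin{align*}
\mathcal U_k&=\{H(\alpha,k+2r)-H(\alpha,k)\geq2r-\sigma\},\\
\mathcal A_k&=\{H(\beta,k+2r)-H(\beta,k)\leq\sigma\}.
\end{align*}
Corollary \ref{inverse} gives
\begin{equation}\label{dichotomy}
\frac1T\sum_{k=0}^{T-1}\PP(\mathcal U_k^c\cap\mathcal A_k^c)=O(\sigma).
\end{equation}
Write $b_k=b+k+r$.

\emph{Step 3: uniform levels are rarely gaps.} Each level contributes at most 1 to the entropy, and $r+j+L\leq2r$. So on $\mathcal U_k$ we have
\[
H(\alpha,k+r+j+L)-H(\alpha,k+r+j)\geq L-\sigma.
\]
Put $a'=b_k+l+j$. By Pinsker's inequality, on $\mathcal U_k$ the law of $[Z]_{a'+L}$ given $\mathcal F$ and $[Z]_{a'}$ is on average within $\sqrt\sigma$ of the uniform law on $2^L$ subintervals. By \eqref{heavy}, the event $a'\in\Gamma$ confines $Z$ to at most $2^{(1-\eps)L}$ of these subintervals, and they are determined by $Y$ and $[Z]_{a'}$. Hence
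\begin{equation}\label{uniformcase}
\PP(\mathcal U_k\text{ and }b_k+l+j\in\Gamma)\leq2^{-\eps L}+\sqrt\sigma.
\end{equation}

\emph{Step 4: atomic levels give orthogonality.} Given $(X,Y,Y',t)$, sample $\tilde X$ from $\mu_{G_{b_k}}$, and put $\tilde\xi=2^b\tilde X\bmod\mathbb Z^d$. Since $a\leq n$ and $b\leq b_k$, both $z=\xi\cdot\eta+t$ and $\tilde z=\tilde\xi\cdot\eta+t$ have law $\beta$ given $\mathcal F$. We always have $|z-\tilde z|\leq2d\,2^{-k-r}$. As $t$ is independent of $(\xi,\tilde\xi,\eta)$, it follows that $\PP([z]_k\neq[\tilde z]_k)\leq2d\sigma$.

In each interval of level $k$, mark one subinterval of level $k+2r$ with the largest $\beta$-mass. A distribution whose largest atom has mass $\rho$ has entropy at least $-\log\rho\geq1-\rho$. So on $\mathcal A_k$ the marked intervals have total mass at least $1-\sigma$. If $z$ and $\tilde z$ both lie in marked intervals and $[z]_k=[\tilde z]_k$, then $|z-\tilde z|\leq\sigma2^{-k-r}$. Therefore
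\[
2\,\EE\big[\mathbf 1_{\mathcal A_k}\,\eta^{\top}\Sigma_{b_k}\eta\big]=\EE\big[\mathbf 1_{\mathcal A_k}\,4^{k+r}(z-\tilde z)^2\big]\leq\sigma^2+4d^2(2\sigma+2d\sigma)=O(\sigma).
\]
Since $\eta^\top\Sigma_{b_k}\eta=O(1)$, estimate \eqref{dichotomy} lets us replace $\mathcal A_k$ by $\mathcal U_k^c$ after averaging over $k$. Now $\mathcal U_k$ and $\Sigma_{b_k}$ depend only on $(X,Y)$, and $\EE[\eta\eta^\top\mid X,Y]-4\Sigma'_l$ is positive semidefinite. Integrating out $Y'$ gives
\begin{equation}\label{atomiccase}
\frac1T\sum_{k=0}^{T-1}\EE\big[\mathbf 1_{\mathcal U_k^c}\tr(\Sigma_{b_k}\Sigma'_l)\big]=O(\sigma).
\end{equation}

\emph{Step 5: summation.} By \eqref{uniformcase}, \eqref{atomiccase} and Markov's inequality,
\[
\frac1T\sum_{k=0}^{T-1}\PP\big(b_k+l+j\in\Gamma\text{ and }\tr(\Sigma_{b_k}\Sigma'_l)\geq\tau\big)\leq2^{-\eps L}+O(\sqrt\sigma/\tau).
\]
Sum this over $b+l\leq n$, using the trivial bound for the pairs excluded in Step 1. Every pair $(b',l)$ with $b'+l\leq n$ and $b'\geq T+r$ occurs as $(b_k,l)$ for exactly $T$ choices of $(b,k)$. Only $O_{T,r}(n)$ pairs have $b'<T+r$. So the limsup in the statement is at most $2^{-\eps L}+O(\sqrt\sigma/\tau)$. Letting $r\to\infty$ completes the proof.
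\end{proof}

We now pass from orthogonality to ranks. The set $G_b$ lies close to a sphere centred at $Y$, so it is also nearly orthogonal to $X-Y$. This gains one dimension. Call $(b,l,j)$ a \emph{conflict} if
\[
b+l\leq n,\qquad j\in\{0,1\},\qquad b+l+j\in\Gamma,\qquad p_b+\min\{q_l,d-1\}\geq d.
\]

\begin{lma}\label{conflicts}
If $|X-Y|\geq1/L$, then $p_b=d$ for only $O_L(1)$ values of $b\leq n$. Moreover,
\[
\limsup_{n\to\infty}\frac{\EE\,\#\{\text{conflicts}\}}{n^2}\leq2\big(2^{-\eps L}+\phi(1/L)\big).
\]
\end{lma}

\begin{proof}
Write $e=X-Y$, and let $\|w\|_b=(w^\top\Sigma_bw)^{1/2}$, which is a seminorm. For $x\in G_b$,
\[
\big|2(x-X)\cdot e+|x-X|^2\big|=|Z(x,Y)-Z(X,Y)|\leq2^{-n}.
\]
Hence $\|e\|_b\leq2^{b-n}+d2^{-b}$. Apart from $O_L(1)$ values of $b\leq n$, which we discard, this gives
\begin{equation}\label{radial}
\|e\|_b\leq2^{-L-1}/L.
\end{equation}
If $p_b=d$, then $\|e\|_b\geq2^{-L}|e|$. This proves the first claim.

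Let $W'$ be spanned by the leading $\min\{q_l,d-1\}$ eigenvectors of $\Sigma'_l$. It is a proper subspace which depends only on $Y$. So $\dist(e,W')\geq1/L$ outside an event of probability at most $\phi(1/L)$. Suppose that this inequality holds and that $(b,l,j)$ is a conflict. Let $W$ be spanned by the leading $p_b$ eigenvectors of $\Sigma_b$. The dimensions of $W$ and $W'+\R e$ sum to more than $d$, so these spaces share a unit vector $w=w'+ce$ with $w'\in W'$. Here $|c|\leq L$ and $|w'|\leq L+1$. Since $\|w\|_b\geq2^{-L}$, estimate \eqref{radial} gives $\|w'\|_b\geq2^{-L-1}$. The matrix $\Sigma'_l-4^{-L}w'w'^\top/|w'|^2$ is positive semidefinite, and therefore
\[
\tr(\Sigma_b\Sigma'_l)\geq4^{-L}\frac{\|w'\|_b^2}{|w'|^2}\geq\frac{4^{-2L-1}}{(L+1)^2}.
\]
Apply Lemma \ref{orthogonal} with this value of $\tau$, for $j=0$ and $j=1$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}\label{keyproof}

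Let $\kappa$ be given by Lemma \ref{weighted} for the parameters $\gamma$ and $4\eps$. The lemma applies because of \eqref{parameters}, and $\kappa$ does not depend on $L$. Put $M=n-L$, and for $0\leq b,l\leq M$ define
\[
v_b=\frac1L\log\frac{\mu(G_b)}{\mu(G_{b+L})},\quad v'_l=\frac1L\log\frac{\mu([Y]_l)}{\mu([Y]_{l+L})},\quad f(b)=\bar u_b(X),\quad g(l)=\bar u_l(Y).
\]
Consider the following conditions.
\begin{enumerate}[(a)]
\item $\mu(G_L)\geq2^{-\eps M}\mu(G_0)$ and $\mu([Y]_L)\geq2^{-\eps M}$.
\item $\sum_bv_b\leq\sum_bp_bf(b)+3\eps M$ and $\sum_lv'_l\leq\sum_lq_lg(l)+3\eps M$.
\item $|X-Y|\geq1/L$, and there are at most $\kappa M^2$ conflicts.
\end{enumerate}
There are $2^{dL}$ cubes of level $L$ in $[0,1)^d$, so (a) fails with probability at most $2\cdot2^{dL-\eps M}$. For (b), apply Lemma \ref{inforank} conditionally to $G_b$ and to $[Y]_l$. The terms with index less than $L$ each have expectation at most $d$. By Markov's inequality, (b) fails with probability at most $2\omega(L)/\eps+o(1)$ as $n\to\infty$. By Lemma \ref{conflicts}, (c) fails with probability at most $\phi(1/L)+2\kappa^{-1}(2^{-\eps L}+\phi(1/L))+o(1)$.

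All these bounds tend to zero if we let $n\to\infty$ and then $L\to\infty$. The event $\mathcal S_n$ does not depend on $L$. It therefore suffices to show that, for fixed $L$ and large $n$, the event $\mathcal S_n$ is incompatible with (a)--(c). Suppose that they all hold.

We first bound the information from below. The sum of the $v_b$ telescopes, so
\[
\sum_{b=0}^Mv_b=\frac1L\sum_{i=0}^{L-1}\log\frac{\mu(G_i)}{\mu(G_{M+1+i})}\geq\log\frac{\mu(G_L)}{\mu(G_M)}.
\]
Since $(X,Y)$ is $n$-slow, $\mu(G_0)=2^{-I_n(X,Y)}\geq2^{-(\gamma+\eps)n}$. Also $\mu(G_M)=O_\mu(2^{-sM})$. Using (a), and arguing in the same way for $Y$, we obtain
\begin{equation}\label{lower}
\sum_bv_b\geq(s-\gamma-3\eps)M,\qquad\sum_lv'_l\geq(s-3\eps)M.
\end{equation}

Next we bound it from above. Every $n$-slow pair satisfies
\[
\sum_{a=m}^Mu_a\leq I_n-I_m\leq\gamma(M+1-m)+2\eps M\qquad(0\leq m\leq M).
\]
Hence $f$ and $g$ are $(\gamma,4\eps)$-light. So is the restriction of $1-\mathbf 1_\Gamma$ to $\{0,\dots,M\}$, because $1-\mathbf 1_\Gamma(a)\leq u_a(X,Y)+\eps$. Put
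\[
A_k=\{b\leq M:p_b\geq k\},\qquad B_k=\{l\leq M:q_l\geq k\}.
\]
For $1\leq k\leq d-1$, every triple in $A_k\times B_{d-k}\times\{0,1\}$ with sum in $\Gamma\cap[0,M]$ is a conflict. By (c) and Lemma \ref{weighted},
\[
\sum_{b\in A_k}f(b)+\sum_{l\in B_{d-k}}g(l)\leq(\gamma+22\sqrt\eps)M.
\]
Add these $d-1$ inequalities. Since $\#A_d\leq\eps M$ by Lemma \ref{conflicts}, the result is
\begin{equation}\label{upper}
\sum_bp_bf(b)+\sum_l\min\{q_l,d-1\}\,g(l)\leq(d-1)(\gamma+22\sqrt\eps)M+\eps M.
\end{equation}

Finally, $\min\{q_l,d-1\}\geq\frac{d-1}dq_l$. Combining (b), \eqref{lower} and \eqref{upper} gives
\[
(s-\gamma)+\frac{d-1}d\,s\leq(d-1)(\gamma+22\sqrt\eps)+13\eps.
\]
Thus $(2-1/d)s\leq d(\gamma+22\sqrt\eps)$, that is, $c_ds\leq\gamma+22\sqrt\eps$. This contradicts \eqref{parameters}. The proposition, and with it Theorem \ref{measures}, is proved. \qed

\subsection{Proofs of Theorems \ref{main} and \ref{pinned} and Corollary \ref{sums}}\label{deductions}

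We may assume that $\Haus F>0$. Let $0<s<\Haus F$ and $0<\gamma_0<\min\{1,c_ds\}$. By Frostman's lemma, a compact subset of $F$ carries a probability measure $\mu$ with $\mu(B(x,r))\leq C_0r^s$. Let $V$ be an affine subspace of least dimension with $\mu(V)>0$, and let $d'$ be its dimension. Then $d'\geq1$, since $\mu$ has no atoms. Restrict $\mu$ to a small closed ball in $V$ of positive measure, normalise it, and identify $V$ with $\R^{d'}$ by a suitable isometry. The resulting measure, still called $\mu$, is $s$-admissible. Since $c_{d'}\geq c_d$, Theorem \ref{measures} applies to $\mu$ and $\gamma_0$.

For any $y$ and any bounded Borel set $E\subseteq\R$, the definition of $I_K$ gives
\begin{equation}\label{cover}
\mu\{x:Z(x,y)\in E\text{ and }I_K(x,y)>\gamma_0K\}\leq N(E,2^{-K})\,2^{-\gamma_0K}.
\end{equation}
Squaring is Lipschitz on bounded sets, so it does not increase box or packing dimensions.

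\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\lBoxd D(F)<\gamma_0$, and take $E=Q(\supp\mu)$. Then the right side of \eqref{cover} tends to zero along a subsequence. Integrating in $y$ contradicts Theorem \ref{measures}. So $\lBoxd D(F)\geq\gamma_0$ for all $s$ and $\gamma_0$ as above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pinned}]
Suppose that $\Pack D_y(F)<\gamma_0$ for every $y\in F$. For $y\in\supp\mu$, the set $Z(\supp\mu,y)$ is then covered by countably many compact sets of upper box dimension less than $\gamma_0$. Applying \eqref{cover} to finite unions of these sets shows that $\mu\{x:I_K(x,y)>\gamma_0K\}\to0$. By dominated convergence this again contradicts Theorem \ref{measures}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sums}]
The Cartesian power $F^k\subseteq\R^{kd}$ satisfies $Q(F^k)=kQ(F)$ and $\Haus F^k\geq k\Haus F$. The proof of Theorem \ref{main} bounds the lower box dimension of the set of squared distances itself. Applied to $F^k$, it gives
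\[
\lBoxd kQ(F)\geq\min\{1,\ k\,c_{kd}\Haus F\},
\]
and $k\,c_{kd}=2/d-1/(kd^2)$. The limit exists because $0\in Q(F)$, so the sets $kQ(F)$ increase with $k$.
\end{proof}

\section{Further comments and examples}\label{examples}

\subsection{Lattice examples}

The sets constructed by Falconer \cite{Fa1} remain extremal under repeated addition.

\begin{prop}\label{lattice}
For $0<s\leq d/2$ there is a compact set $F\subseteq\R^d$ with $\Haus F=s$ such that $\lBoxd D(F)\leq2s/d$ and $\lBoxd kQ(F)\leq2s/d$ for every $k$.
\end{prop}

\begin{proof}
Let $(m_i)$ be a sufficiently rapidly increasing sequence of integers, put $\delta_i=m_i^{-d/s}$, and let
\[
F=\bigcap_i\{x\in[0,1]^d:\dist(x,m_i^{-1}\mathbb Z^d)\leq\delta_i\}.
\]
Then $\Haus F=s$, see \cite{Fa1}. Every point of $kQ(F)$ is within $O_k(\delta_i)$ of one of $O_k(m_i^2)$ integer multiples of $m_i^{-2}$. Every point of $D(F)$ is within $O(\delta_i)$ of the square root of one of $O(m_i^2)$ such multiples. Since $m_i^2=\delta_i^{-2s/d}$, both bounds follow.
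\end{proof}

For these sets the limit in Corollary \ref{sums} is exactly $2s/d$. For $s=0$ and for $s>d/2$ the sharpness of the corollary is trivial.

\subsection{The remaining gap}

We have not proved \eqref{expected}: the factor $1-\frac1{2d}$ remains. The lattice example indicates informally where it is lost. Take a grid of spacing $2^{-h}$. Both $X$ and $Y$ branch during the first $h$ scales, and the distance has gaps only after scale $2h$. A sphere, however, contains only about $2^{(d-2)h}$ grid points. After conditioning on the distance, $X$ can therefore fill out $d-1$ dimensions for only about $\frac{d-2}{d-1}h$ scales, and the last digits of $X$ are invisible to our argument. In Corollary \ref{sums} the cost of this one conditioning is shared among $k$ points, which is why the loss vanishes in the limit.

\end{document}
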